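\documentclass[10pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\hs}{\widetilde h}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Macroscopic and edge behavior of a quantum jellium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We study ground states of the many-body Schr\"odinger operator for electrons
  in $\R^3$ attracted by a fixed positive charge $Z$ that fills a body of size
  $R$. The charge may be smeared, as in Wigner's jellium, or carried by point
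  nuclei. There is no container, no neutrality constraint, and no assumption of
  high or low density. We prove that the largest number of electrons bound by
  the body exceeds $Z$ by an amount of exact order $R$, that is $Z^{1/3}$. Near
  neutrality, and uniformly in $R$, the ionization energy lies between two
  positive constants, the locally averaged electric potential has bounded
  exponential moments, the charge fluctuations in balls obey an area law on
  average, and the electron density decays exponentially outside the body. We
  also obtain local bounds on the number of electrons and on their kinetic
  energy which do not depend on the size of the system. The proofs combine an
  inequality for the transfer of one electron, a maximum principle, and a
  rigorous form of the attraction of an electron by its image charge.
\end{abstract}

\maketitle

\section{Introduction}

A jellium is a gas of electrons that repel one another through the Coulomb force
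and are held together by a rigid positive charge. It is usually studied inside a
box and under the constraint of neutrality. Chafa\"i, Garc\'ia-Zelada and Jung
\cite{CGJ} dropped both constraints for a classical gas in the plane. They
determined how many particles the background can hold and how these particles
are distributed. At the determinantal temperature, they found that a nearly
neutral background lets a few particles wander at macroscopic distances. We
answer the corresponding questions for the system that the jellium was invented
to describe, namely quantum electrons in three dimensions, in their ground
state. The answers are different: a large body holds many more electrons than
its own charge, and near neutrality it keeps all of them within a logarithmic
distance. Our arguments use neither an exact solution nor a small parameter, and
they also cover solids made of point nuclei.

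We first describe the quantum system and state the results. Section
\ref{se:facts} collects the standard facts that we use, on Newtonian potentials
and on Schr\"odinger operators. The proofs occupy Section \ref{se:proofs}, and
Section \ref{se:hist} places the results in the history of the subject.

\subsection{Wigner jelliums and solids as quantum Coulomb systems}

Let $g(x)=1/|x|$ on $\R^3$, and write $U_\sigma=g*\sigma$ for the potential of a
measure $\sigma$. The background is a positive measure $\mu$, with compact
support $K$ and total charge $Z>0$. The Hamiltonian of $N$ electrons is
\begin{equation}\label{eq:H}
  H_N=\sum_{i=1}^N\bigl(-\Delta_{x_i}-U_\mu(x_i)\bigr)+\sum_{i<j}g(x_i-x_j),
\end{equation}
acting on the antisymmetric space $\bigwedge^NL^2(\R^3;\mathbb{C}^2)$. We denote
by $\cE_N$ the bottom of its spectrum, with $\cE_0=0$, and by
\[
  I_N=\cE_{N-1}-\cE_N\geq0
\]
the \emph{ionization energy}. A \emph{ground state} is a normalized
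eigenfunction $\Psi$ with eigenvalue $\cE_N$. One exists whenever $I_N>0$, and
it need not be unique. We write $N_{\max}$ for the largest $N$ such that $H_N$
has a ground state.

After summation over the spins, $|\Psi|^2$ is a probability density for the
positions $x_1,\dots,x_N$. We write $\PP$ and $\E$ for the corresponding
probability and expectation. The configuration of the electrons, and the
potential that it creates together with the background, are
\[
  X=\sum_{i=1}^N\delta_{x_i}
  \quad\text{and}\quad
  h=U_X-U_\mu.
\]
When $K$ has size $R$, each of the two terms in $h$ is of order $R^2$ on $K$.

\subsection{Model and main results}

We fix a constant $M\geq1$ and consider two assumptions on the background.
\begin{enumerate}[(H1)]
\item We have $\mu=f\,\dd x+\sum_kZ_k\delta_{a_k}$, with $0\leq f\leq M$,
  $0<Z_k\leq M$, and $|a_k-a_l|\geq1/M$ for $k\neq l$.
\item We have $|x|\leq R$ and $\mu(B(x,r))\geq r^3/M$ for all $x\in K$ and all
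  $1\leq r\leq R$.
\end{enumerate}
Together they imply that $Z$ is of order $R^3$. They hold for a jellium of any
fixed density in a ball or in a cube. They also hold for the nuclei of any
crystal cut along such a shape, and for amorphous arrangements of nuclei. No
symmetry and no smoothness of the surface is required.

Throughout the paper, $c$, $C$ and $R_0$ are positive constants that depend only
on $M$. After a basic local estimate, we address the three questions of
\cite{CGJ}: (a) the values of $N$ for which the system exists, (b) its behavior
at large scales, and (c) its edge.

\begin{theorem}[Local bounds]\label{th:local}
  Assume \textup{(H1)}. For every $N$, every ground state $\Psi$ of $H_N$, and
  every $x\in\R^3$,
  \[
    \E\,\e^{cX(B(x,1))}\leq C
    \quad\text{and}\quad
    \sum_{i=1}^N\int_{\{x_i\in B(x,1)\}}|\nabla_i\Psi|^2\leq C.
  \]
\end{theorem}

This is proved in Section \ref{se:local}.

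The stability of matter controls the kinetic energy on average over the whole
body, see \cite{LS}. Theorem \ref{th:local} gives a bound in every unit ball,
whatever the number of nuclei. Estimates of this kind are what is needed to take
a thermodynamic limit of states rather than of energies, a problem discussed in
\cite{Lewin}. In particular, the point processes $X$, seen from arbitrary
centers, form a tight family.

\begin{theorem}[Binding condition]\label{th:bind}
  Assume \textup{(H1)} and \textup{(H2)} with $R\geq R_0$.
  \begin{enumerate}[\upshape(i)]
  \item If $1\leq N\leq Z+cR$, then $I_N\geq c$, and so $H_N$ has a ground state.
  \item If $N>Z+CR$, then $H_N$ has no ground state.
  \end{enumerate}
  In particular, with other values of the constants,
  \[
    cZ^{1/3}\leq N_{\max}-Z\leq CZ^{1/3}.
  \]
\end{theorem}

This is proved in Section \ref{se:bind}.

The order $R$ is that of the electrostatic capacity of the body. For point
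nuclei, Lieb's bound \cite{Lieb} states that $N_{\max}$ is less than $2Z$ plus
the number of nuclei, which allows an excess of order $Z$. Comparing the
charging energy $(N-Z)^2/R$ with the bulk energy, as in \cite{LL}, cannot detect
an excess smaller than $Z^{2/3}$. From below, we know of no general result
beyond Zhislin's theorem \cite{Zhislin}, which gives binding for $N<Z+1$. Note
that (i) holds even if the individual atoms have no negative ion.

\medskip

The next theorem says that the two terms in $h$ cancel up to a bounded error at
every point of space. We fix a smooth radial probability density $\theta$,
positive on the open unit ball and zero elsewhere.

\begin{theorem}[Macroscopic behavior: screening and area law]\label{th:macro}
  Assume \textup{(H1)} and \textup{(H2)} with $R\geq R_0$, and let
  $|N-Z|\leq cR$. Every ground state of $H_N$ satisfies
  \begin{equation}\label{eq:screen}
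    \sup_{x\in\R^3}\E\,\e^{c|(h*\theta)(x)|}\leq C.
  \end{equation}
  Moreover, for every $x_0\in\R^3$ and every $r\geq1$,
  \begin{equation}\label{eq:area}
    \frac{1}{r^3}\int_{B(x_0,r)}
    \E\Bigl[\bigl(X(B(x,r))-\mu(B(x,r))\bigr)^2\Bigr]\dd x\leq Cr^2.
  \end{equation}
\end{theorem}

This is proved in Section \ref{se:macro}.

In the ground state of the free Fermi gas, the number of particles in a ball of
radius $r$ has a variance of order $r^2\log r$, see \cite{GK}. By
\eqref{eq:area}, the Coulomb interaction removes the logarithm at every density,
however high. The estimate is valid up to the surface of the body.

\medskip

We now turn to the edge. In Thomas--Fermi theory, a neutral system has zero
ionization energy and a density with a power tail \cite{LiSi}. The nearly
neutral classical gas of \cite{CGJ} has a heavy-tailed edge as well. The
Schr\"odinger ground state behaves differently.

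\begin{theorem}[Work function and exponential edge]\label{th:edge}
  Assume \textup{(H1)} and \textup{(H2)} with $R\geq R_0$, and let
  $|N-Z|\leq cR$. Then
  \[
    c\leq I_N\leq C,
  \]
  and every ground state of $H_N$ satisfies, for all $x\in\R^3$ and $r\geq0$,
  \[
    \E X(B(x,1))\leq C\e^{-c\dist(x,K)}
    \quad\text{and}\quad
    \PP\Bigl(\max_{1\leq i\leq N}\dist(x_i,K)\geq C\log R+r\Bigr)\leq C\e^{-cr}.
  \]
\end{theorem}

This is proved in Section \ref{se:edge}.

For a large neutral body, $I_N$ is the work function and $I_{N+1}$ is the
electron affinity. Both are therefore of order one.

\medskip

The proofs start from a fact about classical minimizers: each particle sits at a
minimum of the potential created by the other charges. Lieb combined this fact
with the mean value property to separate the particles, see \cite{LRY}, and
Thoma \cite{Thoma1,Thoma2} developed a version at positive temperature,
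including a maximum principle. For electrons, the Pauli principle is an obstacle
to moving a particle. We get around it by placing the moved electron in a ball
that shrinks when another electron comes close. This gives a quantum substitute
for the classical fact, Lemma \ref{le:transfer}, from which we derive a
differential inequality for the exponential moments of the potential. The lower
bound on $I_N$ comes from polarization. Localizing an electron at a large
distance $\tau$ from the body costs a kinetic energy of order $\tau^{-2}$, while
pushing the other electrons slightly away from it gains at least
$c\tau^{-3/2}$.

Two problems remain open. The first is the convergence of $I_N$ and of
$(N_{\max}-Z)/R$ for a jellium ball as $R\to\infty$. Our methods give orders of
magnitude only. The second is the limit law of the farthest electron, for which
we have only an upper bound. A Gumbel law at a distance of order $\log R$ is the
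natural guess.

\section{Essential facts on potentials and Schr\"odinger operators}\label{se:facts}

The constants $c$ and $C$ may change from line to line, and $R_0$ is increased
whenever necessary. For a random variable $Y$ we use the Orlicz norm
\[
  \|Y\|_{\exp}=\inf\{s>0:\E\,\e^{|Y|/s}\leq2\}.
\]
Up to the values of the constants, $\|Y\|_{\exp}\leq C$ is equivalent to
$\E\,\e^{c|Y|}\leq C$.

\subsection{Newtonian potentials}

Our reference is \cite{Landkof}. We have $-\Delta g=4\pi\delta_0$. For $\ell>0$,
set $\theta_\ell=\ell^{-3}\theta(\cdot/\ell)$ and $g_\ell=g*\theta_\ell$. By
Newton's theorem and scaling, $g_\ell$ is a smooth nonincreasing function of
$|x|$, it equals $g$ outside $B(0,\ell)$, and
\begin{equation}\label{eq:newton}
  g_\ell\leq\min\Bigl(g,\frac{C}{\ell}\Bigr),\qquad
  g-g_\ell\geq\frac{c}{\ell}\ \text{ on }B\Bigl(0,\frac{3\ell}{4}\Bigr),\qquad
  |\nabla g_\ell(x)|+|\partial_\ell g_\ell(x)|\leq\frac{C}{(\ell+|x|)^2}.
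\end{equation}
Under (H1) every unit ball has $\mu$-mass at most $C$. Under (H1) and (H2),
\begin{equation}\label{eq:size}
  cR^3\leq Z\leq CR^3\quad\text{and}\quad g_1*\mu\leq CR^2.
\end{equation}

For $\tau\geq1$, let $K_\tau=\{x:\dist(x,K)\leq\tau\}$. Its \emph{equilibrium
  measure} $\sigma_\tau$ is a probability measure on $\partial K_\tau$ such that
\begin{equation}\label{eq:equil}
  U_{\sigma_\tau}\leq\frac{1}{\mathrm{Cap}(K_\tau)}
  \quad\text{on $\R^3$, with equality on $K$}.
\end{equation}
Since $\mu*\theta$ is carried by $K_\tau$, \eqref{eq:size} gives
$\mathrm{Cap}(K_\tau)\geq cR$. For $x\notin K_\tau$, the \emph{balayage} of
$\delta_x$ onto $K_\tau$ is a positive measure $\omega_x$ on $\partial K_\tau$,
of mass at most one, such that
\begin{equation}\label{eq:balayage}
  U_{\omega_x}\leq g(\cdot-x)\quad\text{on $\R^3$, with equality on $K$}.
\end{equation}
Finally, if $G$ is nonnegative and harmonic on $B(x,20\ell)$, then Harnack's
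inequality and the interior estimates give
\begin{equation}\label{eq:harnack}
  G\geq cG(x)\quad\text{and}\quad|\nabla^2G|\leq C\ell^{-2}G(x)
  \quad\text{on }B(x,10\ell).
\end{equation}

\subsection{Many-body Schr\"odinger operators}

Inequalities between operators are meant in the sense of quadratic forms on
$H^1$. For $a\in\R^3$ and $\varepsilon>0$, Hardy's inequality and the lower
bound for the hydrogen atom read
\begin{equation}\label{eq:hardy}
  g(\cdot-a)^2\leq-4\Delta
  \quad\text{and}\quad
  g(\cdot-a)\leq-\varepsilon\Delta+\frac{1}{4\varepsilon},
\end{equation}
see \cite{LS}. The HVZ theorem states that the essential spectrum of $H_N$ is
$[\cE_{N-1},\infty)$, see for instance \cite{LewinHVZ}. Hence
$\cE_N\leq\cE_{N-1}$, and a strict inequality implies that a ground state
exists. Let $\Psi$ be a ground state and let $w$ be a real bounded Lipschitz
function of the positions, not necessarily symmetric. Testing the eigenvalue
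equation against $w^2\Psi$ gives the localization formula
\begin{equation}\label{eq:ims}
  \langle w\Psi,(H_N-\cE_N)w\Psi\rangle=\E|\nabla w|^2,
\end{equation}
where the gradient is taken in all $3N$ coordinates. These facts remain true if
a fixed repulsive point charge is added to the external potential.

\section{Proofs}\label{se:proofs}

For Theorem \ref{th:edge} we will need our estimates in the presence of one
additional electron, pinned at a point. We therefore fix
$x_*\in\R^3\cup\{\infty\}$, we add $\sum_ig(x_i-x_*)$ to $H_N$ and
$g(\cdot-x_*)$ to $h$, and we keep the notation $H_N$, $\cE_N$, $I_N$, $h$. The
pinned electron is not counted in $N$ or in $X$, and no constant depends on
$x_*$. The case $x_*=\infty$ is the original model. When both models occur
together, the objects of the original one carry a superscript $0$.

\subsection{Proof of Theorem \ref{th:local}}\label{se:local}

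In this subsection we only assume (H1). We first bound the cost of adding an
electron to an arbitrary state. The use of the distance to the nearest particle
in a trial function goes back to Dyson \cite{Dyson}.

\begin{lemma}[Insertion]\label{le:insert}
  For all $n\geq0$, $y\in\R^3$ and $\ell>0$, we have
  $\cE_{n+1}\leq H_n+A_{y,\ell}(X)$ on the antisymmetric $n$-particle space,
  where
  \[
    A_{y,\ell}(X)=(h*\theta_\ell)(y)
    +\frac{C}{\ell^2}\bigl(1+X(B(y,2\ell))\bigr)^{2/3}
    +\frac{C}{\ell}\,\mu(B(y,2\ell)).
  \]
\end{lemma}

\begin{proof}
  Fix a real radial $\phi\in C_c^\infty(B(0,1))$ with $\|\phi\|_2=1$, and set
  $\phi_r=r^{-3/2}\phi(\cdot/r)$. Let $z\in B(y,\ell)$ be distinct from the
  nuclei and from $x_*$, and put
  \[
    r=r(z,X)=\tfrac12\min\bigl(\ell,|x_1-z|,\dots,|x_n-z|\bigr).
  \]
  Given a normalized antisymmetric $n$-particle function $\Theta\in H^1$, define
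  \[
    \Theta^+(x_0,x_1,\dots,x_n)=\phi_{r(z,X)}(x_0-z)\,\Theta(x_1,\dots,x_n),
  \]
  the new electron having spin up. Then $\|\Theta^+\|_2=1$. Where
  $\Theta^+\neq0$, the point $x_0$ is strictly closer to $z$ than all the
  others. The $n+1$ terms in the antisymmetrization of $\Theta^+$ thus live on
  disjoint sets, and the normalized antisymmetrization has the same energy as
  $\Theta^+$.

  Since $\int\phi_r\,\partial_r\phi_r=0$ and $r$ is $\frac12$-Lipschitz in
  $(x_1,\dots,x_n)$,
  \[
    \int|\nabla\Theta^+|^2\dd x_0
    =|\nabla\Theta|^2+\bigl(\|\nabla\phi_r\|_2^2
    +|\nabla r|^2\|\partial_r\phi_r\|_2^2\bigr)|\Theta|^2
    \leq|\nabla\Theta|^2+\frac{C}{r^2}|\Theta|^2.
  \]
  This computation is immediate if $\Theta$ vanishes near the sets $\{x_j=z\}$.
  It extends to all $\Theta\in H^1$ by density and Hardy's inequality. By
  Newton's theorem, the potential energy of the new electron is at most
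  $h(z)+\int_{B(z,\ell)}g(z-\cdot)\,\dd\mu$. Hence
  \[
    \cE_{n+1}\leq H_n+h(z)+\frac{C}{r(z,X)^2}+\int_{B(y,2\ell)}g(z-\cdot)\,\dd\mu.
  \]
  We integrate this against $\theta_\ell(y-z)\dd z$. Let $k=X(B(y,2\ell))$. For
  $0<s\leq\ell$ we have
  \[
    (2r)^{-2}\leq s^{-2}+\sum_j|z-x_j|^{-2}\mathbf{1}_{|z-x_j|<s},
  \]
  and the average of the right-hand side is at most $s^{-2}+Cks\ell^{-3}$. It
  remains to take $s=\ell(1+k)^{-1/3}$.
\end{proof}

From now on, $\Psi$ is a ground state of $H_N$. Let $X'=X-\delta_{x_1}$ and
$h'=h-g(\cdot-x_1)$. We call a function $A(x_1,\dots,x_N)$ \emph{admissible} if,
for almost every $x_1$,
\[
  \cE_N\leq H_{N-1}+A(x_1,\cdot)
\]
on antisymmetric functions of the particles $2,\dots,N$. The constants $0$ and
$-I_N$ are admissible. By Lemma \ref{le:insert}, so is $A_{y,\ell}(X')$, even if
$y$ depends on $x_1$, and so is the larger function $A_{y,\ell}(X)$.

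\begin{lemma}[Transfer]\label{le:transfer}
  Let $w$ be real, bounded, Lipschitz, and symmetric in $x_2,\dots,x_N$. If $A$
  is admissible, then
  \begin{equation}\label{eq:transfer}
    \|\nabla_1(w\Psi)\|_2^2+\E\bigl[w^2\bigl(h'(x_1)-A\bigr)\bigr]\leq\E|\nabla w|^2.
  \end{equation}
  Admissibility is only needed for those $x_1$ for which $w(x_1,\cdot)$ is not
  zero.
\end{lemma}

\begin{proof}
  Insert $H_N=-\Delta_{x_1}+h'(x_1)+H_{N-1}$ into \eqref{eq:ims}, and note that
  $w\Psi$ is antisymmetric in the particles $2,\dots,N$.
\end{proof}

The same inequality holds with any other electron in the role of the first, and
we will usually add these $N$ inequalities.

We work at a scale that grows with the distance to the body. Set
\[
  t(x)=\max\bigl(1,\dist(x,K)\bigr),\qquad
  \ell(x)=\frac{t(x)}{100},\qquad
  B_x(k)=B(x,k\ell(x)).
\]
The function $t$ is $1$-Lipschitz, so it is comparable to $t(x)$ on $B_x(50)$.
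Let $\chi_x$ be a cutoff with values in $[0,1]$, equal to $1$ on $B_x(2)$,
vanishing outside $B_x(3)$, with $|\nabla\chi_x|\leq C/\ell(x)$. We define two
local counts,
\[
  \nu(x)=\sum_i\chi_x(x_i)^2\quad\text{and}\quad m(x)=X(B_x(50))\geq\nu(x).
\]
Let $\mu_x$ be the restriction of $\mu$ to $B_x(50)$. It has mass at most $C$,
and it vanishes unless $t(x)=1$. By \eqref{eq:hardy},
\begin{equation}\label{eq:mux}
  U_{\mu_x}\leq-\tfrac12\Delta+C\ell(x)^{-2}.
\end{equation}

\begin{lemma}[Local bounds at the scale $\ell$]\label{le:local}
  For every $x$, we have
  \[
    \|m(x)\|_{\exp}\leq C
    \quad\text{and}\quad
    \sum_i\|\nabla_i(\chi_x(x_i)\Psi)\|_2^2+\E D(x)\leq C,
  \]
  where $D(x)=\sum_{i\neq j}\chi_x(x_i)^2(g-g_{12\ell(x)})(x_i-x_j)$.
\end{lemma}

\begin{proof}
  We omit the argument $x$. We apply \eqref{eq:transfer} with
  $w=\chi(x_1)F$, where $F$ is symmetric, and with $A=A_{x_1,12\ell}(X')$. For
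  $x_1\in B_x(3)$,
  \[
    h'(x_1)-A\geq\sum_{j\geq2}(g-g_{12\ell})(x_1-x_j)-U_{\mu_x}(x_1)
    -C\ell^{-2}(1+m)^{2/3}.
  \]
  Using \eqref{eq:mux} and summing over the electrons, we get
  \begin{equation}\label{eq:local}
    \frac12\sum_i\|\nabla_i(\chi(x_i)F\Psi)\|_2^2+\E[F^2D]
    \leq\frac{C}{\ell^2}\,\E\bigl[F^2(1+m)^{5/3}\bigr]+2\,\E\bigl[\nu|\nabla F|^2\bigr].
  \end{equation}
  By \eqref{eq:newton}, $D\geq c\ell^{-1}(\nu^2-\nu)$. Take
  $F=\e^{\lambda\nu/2}$, for which
  $|\nabla F|^2\leq C\lambda^2\ell^{-2}\nu F^2$. Since $\ell\geq1/100$, we can
  fix $\lambda>0$ so small that the last term of \eqref{eq:local} is absorbed on
  the left. This leaves
  \[
    \E\bigl[\e^{\lambda\nu}\nu^2\bigr]\leq C\,\E\bigl[\e^{\lambda\nu}(1+m)^{5/3}\bigr].
  \]
  The ball $B_x(50)$ is covered by at most $C$ balls $B_{y_k}(2)$, and we
  include $x$ among the centers $y_k$. Then $m(x)\leq C\max_k\nu(y_k)$, so that
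  \[
    \e^{\lambda\nu(x)}(1+m(x))^{5/3}\leq C\sum_k\e^{\lambda\nu(y_k)}(1+\nu(y_k))^{5/3}.
  \]
  The number $S=\sup_x\E[\e^{\lambda\nu(x)}\nu(x)^2]$ is finite because
  $\nu\leq N$. As $5/3<2$, the last two displays give $S\leq S/2+C$. Hence
  $\|\nu(x)\|_{\exp}\leq C$ for all $x$, and the same follows for $m(x)$. The
  second assertion is now \eqref{eq:local} with $F=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:local}]
  Cover $B(x,1)$ by at most $C$ balls $B_y(2)$ and apply Lemma \ref{le:local}.
  The conclusion also holds in the presence of the pinned electron.
\end{proof}

\subsection{Proof of Theorem \ref{th:bind}}\label{se:bind}

From now on we assume (H1) and (H2) with $R\geq R_0$. Both halves of the theorem
rest on an upper bound for the potential, which we establish first.

We smear each electron at its own scale, and we discard the very remote ones.
Let
\[
  L=(N+R)^4,\qquad
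  \eta(x)=\min\bigl(1,(2-|x|/L)_+\bigr),\qquad
  \kappa=\frac{4R}{Z}\leq\frac12,
\]
and define
\[
  \hs(x)=\sum_j\eta(x_j)\,g_{\ell(x_j)}(x-x_j)-(1-\kappa)(g_1*\mu)(x).
\]
The factors $\eta$ and $1-\kappa$ will matter only in Section \ref{se:macro}.
They change $\hs$ by at most $CN/L+C\kappa R^2\leq C$. For fixed $N$, the
function $\hs$ is bounded, smooth in $x$, and Lipschitz in the positions. It
tends to $0$ as $x\to\infty$, uniformly in the positions, and we set
$\hs(\infty)=0$.

Let $h^x$ be the part of $h$ created by the charges outside $B_x(50)$, including
the background and the pinned electron. It is harmonic in that ball. Define
\[
  \Xi(x)=1+m(x)+\sum_j(1+|x-x_j|)^{-4},\qquad\Xi(\infty)=0.
\]
Since $(1+|x|)^{-4}$ is integrable on $\R^3$, Theorem \ref{th:local}, Lemma
\ref{le:local} and the triangle inequality give $\|\Xi(x)\|_{\exp}\leq C$. For
every configuration and every $z\in B_x(30)$, we have
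\begin{equation}\label{eq:compare}
  |\hs(z)-h^x(z)|\leq C\Xi(x),\qquad
  A_{z,\ell(x)}(X)\leq\hs(z)+C\Xi(x),\qquad
  \sum_j|\nabla_{x_j}\hs(z)|^2\leq C\Xi(x).
\end{equation}
Indeed, an electron outside $B_x(50)$ satisfies $|z-x_j|\geq\ell(x_j)$, so that
smearing it has no effect at $z$. Each electron inside contributes at most $C$
to $\hs(z)$. The background and the pinned electron contribute at most $C$ to
$|\hs(z)-h^x(z)|$. This proves the first bound. The second follows, because
$(h*\theta_{\ell(x)})(z)\leq h^x(z)+C(1+m(x))$. The third follows from
\eqref{eq:newton} and from $\ell(x_j)+|z-x_j|\geq c(1+|x-x_j|)$, the derivatives
of $\eta$ contributing at most $CNL^{-4}$.

\begin{lemma}[Electrons avoid high potentials]\label{le:avoid}
  Let $x\in\R^3$, $y\in\R^3\cup\{\infty\}$, and $u=\hs(x)-\hs(y)$. Then
  \begin{equation}\label{eq:hess}
    \E\Bigl[\nu(x)\sup_{B_x(10)}|\nabla^2h^x|\Bigr]\leq C,
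  \end{equation}
  and, if $0<\varepsilon\leq c$ and $0<\lambda\leq c\varepsilon$,
  \begin{equation}\label{eq:avoid}
    \E\bigl[\nu(x)\e^{\lambda u}\bigr]\leq C\varepsilon\,\E\,\e^{\lambda u}+C.
  \end{equation}
\end{lemma}

\begin{proof}
  Write $\nu=\nu(x)$ and $\Xi=\Xi(x)+\Xi(y)$. We move an electron located near
  $x$ either to $y$ or to another point near $x$, favoring the targets where the
  potential is low. Let $\sigma$ be the average of $\delta_y$ and of the uniform
  probability measure on $B_x(30)$, and set
  \[
    \Lambda=-\log\int\e^{-\hs}\dd\sigma,\qquad p_z=\e^{\Lambda-\hs(z)}.
  \]
  Then $\int p_z\,\dd\sigma(z)=1$, and by Jensen's inequality
  \[
    \int\hs(z)p_z\,\dd\sigma(z)=\Lambda-\int p_z\log p_z\,\dd\sigma(z)\leq\Lambda.
  \]
  By \eqref{eq:compare}, for $\sigma$-almost every $z$ the function
  $\hs(z)+C\Xi$ is admissible, and $|\nabla\log p_z|^2\leq C\Xi$. We apply
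  \eqref{eq:transfer} with this admissible function and with
  $w=\chi_x(x_1)F\sqrt{p_z}$, where $F$ is symmetric. On the support of $w$ we
  have $h'(x_1)\geq h^x(x_1)-U_{\mu_x}(x_1)$. Using \eqref{eq:mux}, integrating
  in $z$, and summing over the electrons, we obtain
  \begin{equation}\label{eq:soft}
    \E\Bigl[F^2\sum_i\chi_x(x_i)^2\bigl(h^x(x_i)-\Lambda\bigr)\Bigr]
    \leq C\,\E\bigl[F^2(1+\nu)\Xi+\nu|\nabla F|^2\bigr].
  \end{equation}

  The function $\e^{-h^x}$ is subharmonic in $B_x(50)$. On $B_x(20)$ it is
  therefore at most $C$ times its average over $B_x(30)$, hence at most
  $\e^{-\Lambda+C\Xi}$ by \eqref{eq:compare}. We also have
  $\Lambda\leq\hs(y)+\log2$. So for $C$ large enough, the harmonic function
  \[
    G=h^x-\Lambda+C\Xi
  \]
  is nonnegative on $B_x(20)$ and satisfies $G(x)\geq u$. By
  \eqref{eq:harnack} and \eqref{eq:soft},
  \begin{equation}\label{eq:G}
    \E\bigl[F^2\nu\,G(x)\bigr]\leq C\,\E\bigl[F^2(1+\nu)\Xi+\nu|\nabla F|^2\bigr].
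  \end{equation}
  The choice $F=1$, together with \eqref{eq:harnack}, gives \eqref{eq:hess}.

  Next take $F^2=\e^{\lambda u}(1+u^2)^{-1/2}$, so that
  $|\nabla F|^2\leq CF^2\Xi$. On the event $\{u\geq\Xi/\varepsilon\}$ we have
  $\e^{\lambda u}\leq2F^2G(x)$ and $F^2\Xi\leq\varepsilon\e^{\lambda u}$. On its
  complement, both $\nu\e^{\lambda u}$ and $F^2(1+\nu)\Xi$ are at most
  $\Xi^2\e^{\lambda\Xi/\varepsilon}$, whose expectation is bounded when
  $\lambda\leq c\varepsilon$. Thus \eqref{eq:G} yields
  \[
    \E\bigl[\nu\e^{\lambda u}\bigr]\leq C\varepsilon\,\E\bigl[(1+\nu)\e^{\lambda u}\bigr]+C,
  \]
  which implies \eqref{eq:avoid} for small $\varepsilon$.
\end{proof}

\begin{lemma}[Maximum principle]\label{le:max}
  There exist $\lambda>0$, depending only on $M$, and a smooth function
  $b:\R^3\to[\frac12,2]$ with
  \[
    b(x)=1+\frac{\lambda\beta}{|x|}+o\Bigl(\frac1{|x|}\Bigr)\ \text{ as }x\to\infty,
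    \qquad0\leq\beta\leq C\log L,
  \]
  with the following property. Let $y\in\R^3\cup\{\infty\}$ and
  $\Phi_y(x)=\E\,\e^{\lambda(\hs(x)-\hs(y))}$. If $\Phi_y/b$ attains its
  supremum on $\R^3$, then $\Phi_y\leq C$ on $\R^3$. Consequently,
  \begin{equation}\label{eq:upper}
    \sup_x\E\,\e^{\lambda\hs(x)}\leq C.
  \end{equation}
\end{lemma}

\begin{proof}
  Write $\widetilde\mu=\mu*\theta$. An electron contributes to $\Delta\hs(x)$
  only if it lies in $B_x(2)$ and $|x|\leq3L$. Hence
  \[
    \Delta\hs(x)\geq2\pi\widetilde\mu(x)-Ct(x)^{-3}\mathbf{1}_{|x|\leq3L}\,\nu(x).
  \]
  We dominate the factor in front of $\nu$ as follows. Let $\vartheta$ be the
  probability density proportional to $(1+|x|^2)^{-11/4}$. Let $\psi_0$ be
  smooth and radial, supported in $\{R/2\leq|x|\leq4L\}$, with
  $0\leq\psi_0(x)\leq|x|^{-3}$, and $\psi_0(x)=|x|^{-3}$ for $R\leq|x|\leq3L$.
  Set
  \[
    \psi=\mu*\vartheta+\psi_0>0.
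  \]
  If $|x|\leq2R$, then (H2) gives $\mu(B(x,2t(x)))\geq ct(x)^3$, and so
  $(\mu*\vartheta)(x)\geq ct(x)^{-5/2}$. If $|x|\geq2R$, then $t(x)\geq|x|/2$.
  In both cases $t(x)^{-3}\mathbf{1}_{|x|\leq3L}\leq C\psi(x)$. Since
  $\Delta\e^{\lambda u}\geq\lambda\e^{\lambda u}\Delta u$, the bound
  \eqref{eq:avoid} gives
  \begin{equation}\label{eq:diffineq}
    \frac{\Delta\Phi_y}{\Phi_y}\geq
    \lambda\Bigl(2\pi\widetilde\mu-C\psi\Bigl(\varepsilon+\frac1{\Phi_y}\Bigr)\Bigr).
  \end{equation}
  We fix $\varepsilon$ so small that $C\varepsilon\leq\pi/8$ in this inequality.

  By Newton's theorem, $|g*\vartheta-g_1|(x)\leq C(1+|x|)^{-7/2}$, which is
  integrable. Also $U_{\psi_0}\leq C/R$. Therefore
  \[
    b_0=U_{\psi-\widetilde\mu}=(g*\vartheta-g_1)*\mu+U_{\psi_0}
  \]
  is bounded by $C$, and $|x|\,b_0(x)\to\int\psi_0\leq C\log L$ at infinity. We
  take $b=1+\lambda b_0/8$, with $\lambda\leq c\varepsilon$ so small that
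  $\frac12\leq b\leq2$. At a maximum point of $\Phi_y/b$,
  \[
    \frac{\Delta\Phi_y}{\Phi_y}\leq\frac{\Delta b}{b}
    =\frac{\pi\lambda}{2b}(\widetilde\mu-\psi)
    \leq\lambda\Bigl(\pi\widetilde\mu-\frac{\pi}{4}\psi\Bigr).
  \]
  Comparing with \eqref{eq:diffineq} and dividing by $\psi>0$, we find
  $\Phi_y\leq C$ at this point, and hence everywhere.

  Finally $\Phi_\infty/b\to1$ at infinity. So either its supremum equals $1$ or
  it is attained, and \eqref{eq:upper} holds in both cases.
\end{proof}

The next lemma is our version of the image attraction.

\begin{lemma}[Polarization]\label{le:image}
  For every $\Gamma\geq1$ there is $\tau_0(\Gamma)$, depending also on $M$, with
  the following property. Suppose that $\tau_0(\Gamma)\leq\tau\leq R$, that
  $\dist(x_*,K)\geq\tau^2$, and that $y$ satisfies $\dist(y,K)=\tau$ and
  $\E\hs(y)\geq-\Gamma$. Then
  \begin{equation}\label{eq:image}
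    \cE_{N+1}\leq\cE_N+\E h(y)-\tau^{-2}
    \quad\text{and}\quad
    \cE^0_{N+1}\leq\langle\Psi,H_N^0\Psi\rangle+\E h^0(y)-\tau^{-2}.
  \end{equation}
\end{lemma}

\begin{proof}
  The constants below do not depend on $\Gamma$ or $\tau$, and $\tau$ is taken
  large.

  \emph{Many electrons are close to $y$.} By \eqref{eq:upper} we have
  $\E\hs\leq C$ everywhere, so that
  \[
    \E\bigl[\hs(y)-(\hs*\theta_{3\tau})(y)\bigr]\geq-\Gamma-C.
  \]
  The bracket is the integral of $(g-g_{3\tau})(y-\cdot)$ against the smeared
  charges that define $\hs$. By (H2) and \eqref{eq:newton}, the background
  contributes at most $-c\tau^2$. An electron contributes only if it lies in
  $B(y,4\tau)$, and then at most $g_{\ell(x_j)}(y-x_j)\leq C/\tau$. It follows
  that $\E X(B(y,4\tau))\geq c\tau^3$.

  For $\varrho\leq1/(100M)$, Hardy's inequality and Lemma \ref{le:local} give
  $\E X(B(a_k,2\varrho))\leq C\varrho^2$ for each nucleus. Moreover
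  $\E X(B_y(1))\leq C$. Let $O$ be the set of points of
  $B(y,4\tau)\setminus B_y(1)$ at distance at least $2\varrho$ from the nuclei.
  Fixing $\varrho$ small in terms of $M$, we get
  \begin{equation}\label{eq:present}
    \E X(O)\geq c\tau^3.
  \end{equation}

  \emph{The displacement.} Choose a smooth $\varphi$ with values in $[0,1]$ and
  with first and second derivatives bounded by $C$. We require $\varphi=1$ on
  $O$, and $\varphi=0$ outside $B(y,5\tau)$ and within distance $\varrho$ of the
  nuclei. Set
  \[
    v(x)=\varphi(x)\frac{x-y}{\tau},\qquad T_s(x)=x+sv(x).
  \]
  The field $v$ and its first two derivatives are bounded by $C$. For
  $|s|\leq c$, the map $T_s$ is thus a diffeomorphism, with Jacobian $J_s$.
  Define the normalized antisymmetric function $\Psi_s$ by
  \[
    \Psi_s(T_sx_1,\dots,T_sx_N)\prod_iJ_s(x_i)^{1/2}=\Psi(x_1,\dots,x_N),
  \]
  and let $e(s)=\langle\Psi_s,H_N\Psi_s\rangle$. From now on $s=\tau^{-5/2}$.
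  Since $e(-s)\geq e(0)=\cE_N$, we have
  \[
    e(s)-\cE_N\leq e(s)+e(-s)-2e(0).
  \]

  \emph{The cost of the displacement.} We claim that this second difference
  satisfies
  \begin{equation}\label{eq:cost}
    e(s)+e(-s)-2e(0)\leq Cs^2\tau^3\log\tau.
  \end{equation}
  The kinetic energy of $\Psi_s$ equals
  \[
    \sum_i\int\bigl|DT_s(x_i)^{-\top}
    \bigl(\nabla_i\Psi-\tfrac12\Psi\,\nabla\log J_s(x_i)\bigr)\bigr|^2.
  \]
  Its second derivative in $s$ is bounded by
  $C\sum_i\int_{\{x_i\in B(y,5\tau)\}}(|\nabla_i\Psi|^2+|\Psi|^2)$, which is at
  most $C\tau^3$ by Theorem \ref{th:local}.

  For the potential energy, we fix a configuration and let
  $\mathcal{J}=\{j:x_j\in B(y,6\tau)\}$. Since
  $|v(x_i)-v(x_j)|\leq C\min(1,|x_i-x_j|)$, the pairs within $\mathcal{J}$
  contribute at most $Cs^2P$ to the second difference, where
  \[
    P=\sum_{i\neq j\in\mathcal{J}}\min\bigl(|x_i-x_j|^{-1},|x_i-x_j|^{-3}\bigr).
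  \]
  We have $\E P\leq C\tau^3\log\tau$. This follows from the bound on $\E D$ in
  Lemma \ref{le:local} for the pairs at distance less than $1$, and from the
  second moments of the local counts.

  What remains is the energy of the moving electrons in the potential
  \[
    W=g(\cdot-x_*)+\sum_{j\notin\mathcal{J}}g(\cdot-x_j)-U_\mu.
  \]
  Cover $B(y,5\tau)$ by at most $C\tau^3$ balls $B_x(2)$, and consider an
  electron $x_i\in B_x(2)$ with $v(x_i)\neq0$. The segment between $T_{-s}x_i$
  and $T_sx_i$ lies in $B_x(10)$. We write
  \[
    W=h^x+W_1-W_2-U_{\mu_x},
  \]
  where $W_1$ is the potential of the electrons in $B_x(50)$ that are not
  indexed by $\mathcal{J}$, possibly including the pinned one, and $W_2$ is the
  potential of the electrons of $\mathcal{J}$ outside $B_x(50)$. We bound the
  second differences of these four terms along the segment.
  \begin{itemize}
  \item That of $h^x$ is at most $Cs^2\sup_{B_x(10)}|\nabla^2h^x|$.
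  \item That of $W_1$ is at most $Cs^2(1+m(x))$, because its sources are at
    distance at least $\tau$ from $x_i$.
  \item That of $W_2$ is at most
    $Cs^2\sum_{j\in\mathcal{J}\setminus\{i\}}(1+|x_i-x_j|)^{-3}$.
  \item That of $U_{\mu_x}$ is at most $Cs^2\log(1/s)$. Indeed, the nuclei are
    at distance at least $\varrho$ from $x_i$, while for the bounded density $f$
    we use
    $\int_{|z|\leq1}|g(z+\xi)+g(z-\xi)-2g(z)|\,\dd z\leq Cs^2\log(1/s)$ for
    $|\xi|\leq Cs$.
  \end{itemize}
  We sum over the electrons, of which $B_x(2)$ contains at most $\nu(x)$, and we
  take the expectation. By \eqref{eq:hess}, Lemma \ref{le:local} and the bound
  on $\E P$, this proves \eqref{eq:cost}.

  \emph{The gain.} We apply Lemma \ref{le:insert} in the state $\Psi_s$, at the
  point $y$, with $\ell=\ell(y)=\tau/100$. The map $T_s$ multiplies $x-y$ by
  $1+s\varphi(x)/\tau\geq1$. So it increases neither $X(B(y,2\ell))$ nor any of
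  the terms $g_\ell(y-x_j)$. If $x_j\in O$, it decreases $g_\ell(y-x_j)$ by at
  least $s/(8\tau^2)$. Moreover $B(y,2\ell)$ does not meet $K$, and in
  particular $(h*\theta_\ell)(y)\leq h(y)$. By \eqref{eq:present} and
  \eqref{eq:cost},
  \[
    \cE_{N+1}\leq\cE_N+Cs^2\tau^3\log\tau+\E h(y)-cs\tau+C\tau^{-2}.
  \]
  Since $s\tau=\tau^{-3/2}$ and $s^2\tau^3=\tau^{-2}$, the first inequality in
  \eqref{eq:image} follows for large $\tau$.

  The moving electrons are at distance at least $\tau^2/2$ from $x_*$. Their
  interaction with $x_*$ therefore changes by at most $Cs/\tau$ in expectation,
  and
  \[
    \langle\Psi_s,H_N^0\Psi_s\rangle
    \leq\langle\Psi,H_N^0\Psi\rangle+Cs^2\tau^3\log\tau+Cs/\tau.
  \]
  Applying Lemma \ref{le:insert} to the original model in the same way gives the
  second inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:bind} \textup{(i)}]
  We prove a slightly stronger statement: there are $\tau_1\geq1$ and
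  $c_0,c_1\in(0,1)$, depending only on $M$, such that
  \begin{equation}\label{eq:bind}
    I_N\geq c_1\quad\text{whenever}\quad1\leq N\leq Z+c_0R
    \quad\text{and}\quad\dist(x_*,K)\geq\tau_1^2.
  \end{equation}
  We argue by induction, starting from the vacuum $N=0$. Suppose that $H_N$ has
  a ground state and that $N+1\leq Z+c_0R$. By Lemma \ref{le:insert} and
  \eqref{eq:compare}, there is a constant $C_1$ such that
  $\cE_{N+1}\leq\cE_N+\E\hs(y)+C_1$ for all $y$. Let $\Gamma=C_1+1$ and
  $\tau_1=\tau_0(\Gamma)$.

  If $\E\hs(y)<-\Gamma$ for some $y$, as happens when $N=0$, then
  $I_{N+1}\geq1$. Otherwise, Lemma \ref{le:image} applies at every
  $y\in\partial K_{\tau_1}$. We integrate its first inequality against
  $\sigma_{\tau_1}$. By \eqref{eq:equil}, counting the pinned electron,
  \[
    \int\E h\,\dd\sigma_{\tau_1}\leq\frac{N+1-Z}{\mathrm{Cap}(K_{\tau_1})}\leq Cc_0.
  \]
  For $c_0$ small, this gives $I_{N+1}\geq c_1:=1/(2\tau_1^2)$. In both cases
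  $H_{N+1}$ has a ground state by the HVZ theorem, and the induction continues.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:bind} \textup{(ii)}]
  Here $x_*=\infty$. Suppose that $H_N$ has a ground state and that
  $Q=N-Z\geq R$. Then $N\leq CQ^3$, and $L$ is of order $N^4$. With
  $\zeta=1-\eta$, set
  \[
    Q_0=X(B(0,2R))-Z,\qquad
    m_0=X(\{2R\leq|x|\leq2L\}),\qquad
    \nu_0=\sum_i\zeta(x_i)^2,
  \]
  so that $Q\leq Q_0+m_0+\nu_0$. By Newton's theorem, the average of $\hs$ over
  the sphere $|x|=3R$ is at least $Q_0/(3R)$. Hence \eqref{eq:upper} gives
  $\E Q_0\leq CR$. The shell that defines $m_0$ is covered by at most $C\log Q$
  balls $B_x(50)$, so $\|m_0\|_{\exp}\leq C\log Q$. It remains to bound
  $\E\nu_0$, for which we use two transfers.

  We first send a remote electron to infinity, with the weight of Benguria and
  Lieb, see \cite{Lieb}. In \eqref{eq:transfer} take $A=0$ and
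  $w^2=\zeta(x_1)^2\min(|x_1|,k)$, so that $|\nabla w|^2\leq C/L$. We sum over
  the electrons and let $k\to\infty$, using monotone convergence for the
  repulsion and dominated convergence for the attraction. For $|x_i|\geq L$ and
  $|z|\leq2R$ we have $|x_i|g(x_i-z)=1+O(R/L)$. So the charges in $B(0,2R)$
  contribute at least $\nu_0(Q_0-1)$. Since $|x_i|+|x_j|\geq|x_i-x_j|$, the
  pairs of remote electrons contribute at least
  $\sum_{i<j}\zeta(x_i)^2\zeta(x_j)^2\geq\nu_0(\nu_0-1)/2$. Therefore
  \begin{equation}\label{eq:far1}
    \E\bigl[\nu_0(2Q_0+\nu_0-3)\bigr]\leq2.
  \end{equation}

  We next bring a remote electron closer. Take $w=\zeta(x_1)$, and let $A$ be
  the average of $A_{y,N^2/4}(X)$ over the sphere $|y|=N^2$. Its main term is
  the integral of $h$ against a radial probability measure. The potential of
  this measure equals a constant $u_0\geq1/(2N^2)$ on $K$, and it is at most
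  $\min(u_0,g)$ everywhere. Thus
  \[
    A\leq u_0(Q_0+m_0)+\frac NL+CN^{2/3-4}\leq u_0\Bigl(Q_0+m_0+\frac12\Bigr).
  \]
  On the support of $w$ we have $h'(x_1)\geq-2Z/L\geq-u_0/2$. Also
  $N|\nabla w|^2\leq u_0$. So \eqref{eq:transfer} gives
  \begin{equation}\label{eq:far2}
    \E\bigl[\nu_0(-Q_0-m_0-1)\bigr]\leq1.
  \end{equation}

  Adding \eqref{eq:far1} and \eqref{eq:far2}, and using $Q_0+\nu_0\geq Q-m_0$,
  we obtain $\E[\nu_0(Q-2m_0-4)]\leq3$. The event $\{m_0>Q/8\}$ has probability
  at most $2\e^{-cQ/\log Q}$, while $\nu_0m_0\leq N^2\leq CQ^6$. Since
  $Q\geq R_0$ is large, it follows that $\E\nu_0\leq1$. We conclude that
  $Q\leq CR+C\log Q+1$, and hence that $Q\leq CR$.
\end{proof}

\subsection{Proof of Theorem \ref{th:macro}}\label{se:macro}

We now bound the potential from below, by applying Lemma \ref{le:max} with a
finite $y$. The total charge determines the behavior of $\Phi_y$ at infinity,
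and the factor $1-\kappa$ was introduced to give it the right sign.

\begin{lemma}[Two-sided bound]\label{le:two}
  If $Z-2R\leq N\leq Z+c_0R$ and $\dist(x_*,K)\geq\tau_1^2$, then every ground
  state of $H_N$ satisfies $\sup_y\|\hs(y)\|_{\exp}\leq C$.
\end{lemma}

\begin{proof}
  We first exclude remote electrons. By \eqref{eq:bind}, we have
  $h'(x_1)+I_N\geq c_1/2$ when $|x_1|\geq R_1:=R+2Z/c_1$. Apply
  \eqref{eq:transfer} with $A=-I_N$ and
  \[
    w=\min\bigl(\e^{\alpha(|x_1|-R_1)_+}-1,\,k\bigr),\qquad\alpha^2=c_1/8.
  \]
  Since $|\nabla w|^2\leq2\alpha^2(1+w^2)$, we get $\E w^2\leq1$ for every $k$.
  Now $R_1\leq CR^3$ and $L$ is of order $R^{12}$. Hence the event
  $\{\max_j|x_j|>L\}$ has probability at most $\e^{-cL}$.

  Let $\widetilde Q=\sum_j\eta(x_j)-(1-\kappa)Z$. Outside this event,
  $\widetilde Q=N-Z+4R\geq2R$. For every configuration, $|\widetilde Q|$ and
  $|\hs|$ are at most $CR^3$. Fix $y\in\R^3$ and write
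  $\Phi_y(\infty)=\E\,\e^{-\lambda\hs(y)}\geq\e^{-CR^3}$. Then
  \[
    \E\bigl[\widetilde Q\,\e^{-\lambda\hs(y)}\bigr]
    \geq2R\,\Phi_y(\infty)-\e^{CR^3-cL}\geq R\,\Phi_y(\infty).
  \]
  As $x\to\infty$ with $N$ fixed, $\hs(x)=\widetilde Q/|x|+O(|x|^{-2})$
  uniformly in the configuration. Therefore
  \[
    \frac{\Phi_y(x)}{b(x)}\geq\Phi_y(\infty)
    \Bigl(1+\frac{\lambda(R-\beta)}{|x|}+o\Bigl(\frac1{|x|}\Bigr)\Bigr).
  \]
  Since $\beta\leq C\log R<R$, the function $\Phi_y/b$ takes values larger than
  its limit $\Phi_y(\infty)$ at infinity. So it attains its supremum, and Lemma
  \ref{le:max} gives $\E\,\e^{-\lambda\hs(y)}\leq C$. Together with
  \eqref{eq:upper}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:macro}]
  Here $x_*=\infty$. For $x_j$ outside $B(x,1)\cup B_x(50)$, both $g_1(x-x_j)$
  and $g_{\ell(x_j)}(x-x_j)$ equal $g(x-x_j)$. Hence
  \[
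    |(h*\theta)(x)-\hs(x)|\leq C\bigl(1+m(x)+X(B(x,1))\bigr),
  \]
  and \eqref{eq:screen} follows from Lemma \ref{le:two} and the local bounds.

  For \eqref{eq:area}, let $q=X-\mu$, let $\iota$ be the indicator function of
  $B(0,r)$, and let $k=\iota-\iota*\theta$. Then $q(B(x,r))=(q*\iota)(x)$ and
  \[
    q*\iota=-\frac1{4\pi}(h*\theta)*\Delta\iota+q*k.
  \]
  On $B(x_0,r)$, the right-hand side does not change if we restrict $h*\theta$
  and $q$ to $B'=B(x_0,4r)$. The Fourier transform of $\iota$ satisfies
  $|\widehat\iota(\xi)|\leq Cr|\xi|^{-2}$, and
  $|1-\widehat\theta(\xi)|\leq C\min(1,|\xi|^2)$. Thus
  \[
    |\widehat{\Delta\iota}(\xi)|\leq Cr
    \quad\text{and}\quad
    |\widehat k(\xi)|\leq\frac{Cr}{1+|\xi|^2}.
  \]
  In dimension three, $(1+|\xi|^2)^{-2}$ is a multiple of the Fourier transform
  of $\e^{-|x|}$. Plancherel's theorem now gives
  \[
    \int_{B(x_0,r)}|q*\iota|^2\leq
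    Cr^2\int_{B'}|h*\theta|^2
    +Cr^2\iint_{B'\times B'}\e^{-|x-y|}\,\dd|q|(x)\,\dd|q|(y).
  \]
  Both integrals on the right have expectation at most $Cr^3$, by
  \eqref{eq:screen} and Theorem \ref{th:local}.
\end{proof}

\subsection{Proof of Theorem \ref{th:edge}}\label{se:edge}

We show that pinning one electron away from the body raises the energy by a
definite amount. The decay then follows by a weighted estimate in the manner of
\cite{HO,Agmon}.

\begin{proof}[Proof of Theorem \ref{th:edge}]
  Let $|N-Z|\leq c_0R$. The lower bound on the ionization energy is
  \eqref{eq:bind}.

  \emph{The energy barrier.} By Lemma \ref{le:two}, there is a constant $\Gamma$
  such that $\E\hs\geq-\Gamma$ in every ground state covered by that lemma. Let
  $\tau=\max(\tau_1,\tau_0(\Gamma))$ and $\gamma=\min(c_1,\tau^{-2})$. Fix $x$
  with $\dist(x,K)\geq\tau^2$, and pin an electron at $x_*=x$. By
  \eqref{eq:bind}, the system of $N-1$ electrons has a ground state $\Psi^x$.
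  Write $\E^x$ for its expectation and
  $e^x=\langle\Psi^x,H^0_{N-1}\Psi^x\rangle$. The second inequality of Lemma
  \ref{le:image} gives
  \[
    \cE_N^0\leq e^x+\E^xh^0(y)-\gamma\quad\text{for all }y\in\partial K_\tau.
  \]
  By \eqref{eq:bind} we also have
  $\cE_N^0\leq\cE_{N-1}^0-\gamma\leq e^x-\gamma$. We integrate the former
  inequality against the balayage $\omega_x$, and add the latter with weight
  $1-\omega_x(\R^3)$. Since $\int h^0\dd\omega_x\leq h^0(x)$ by
  \eqref{eq:balayage}, we obtain
  \[
    \cE_N^0\leq e^x+\E^xh^0(x)-\gamma.
  \]
  The operator $H^0_{N-1}+h^0(x)$ differs from the pinned Hamiltonian by the
  constant $U_\mu(x)$. So $\Psi^x$ is also its ground state, and we have proved
  the operator inequality
  \begin{equation}\label{eq:barrier}
    \cE_N^0\leq H^0_{N-1}+h^0(x)-\gamma
    \quad\text{whenever }\dist(x,K)\geq\tau^2.
  \end{equation}

  \emph{Decay.} We return to a ground state of the original $N$-electron model.
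  By \eqref{eq:barrier}, $A=h'(x_1)-\gamma$ is admissible where
  $\dist(x_1,K)\geq\tau^2$. Fix $x\in\R^3$ and apply \eqref{eq:transfer} with
  the weight $w(x_1)$, where
  \[
    w(z)=\e^{-\alpha|z-x|}\min\bigl(1,(\dist(z,K)-\tau^2)_+\bigr),
    \qquad\alpha^2=\gamma/4.
  \]
  This gives $\gamma\,\E\int w^2\dd X\leq\E\int|\nabla w|^2\dd X$. Since
  \[
    |\nabla w(z)|^2\leq\frac\gamma2w(z)^2
    +2\e^{-2\alpha|z-x|}\mathbf{1}_{\dist(z,K)\leq\tau^2+1},
  \]
  Theorem \ref{th:local} yields $\E\int w^2\dd X\leq C\e^{-\alpha\dist(x,K)}$.
  This proves the bound on $\E X(B(x,1))$ when $\dist(x,K)\geq\tau^2+2$. For the
  other values of $x$, it follows from Theorem \ref{th:local}. Summing over a
  covering by unit balls, we get
  \begin{equation}\label{eq:outside}
    \E X(\{z:\dist(z,K)\geq r\})\leq CR^3\e^{-cr},\qquad r\geq0,
  \end{equation}
  which implies the bound on the farthest electron.

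  \emph{Upper bound on the ionization energy.} By \eqref{eq:outside},
  $\E X(B(0,2R))\geq N-1\geq cR^3$. Hence there is a point $x$ with
  $\E\nu(x)\geq c$. We apply \eqref{eq:transfer} with $w=\chi_x(x_1)$ and
  $A=-I_N$. Using $h'\geq h^x-U_{\mu_x}$ and \eqref{eq:mux}, we find
  \[
    I_N\,\E\nu(x)\leq\E\Bigl[\nu(x)\sup_{B_x(3)}|h^x|\Bigr]+C.
  \]
  By the mean value property and \eqref{eq:compare}, the supremum is at most
  $C\Xi(x)$ plus $C$ times the average of $|\hs|$ over $B_x(30)$. Its second
  moment is bounded by Lemma \ref{le:two}. The Cauchy--Schwarz inequality then
  gives $I_N\leq C$.
\end{proof}

\section{Historical comments}\label{se:hist}

The edge of the jellium is as old a subject as its bulk. Wigner used the model
to study correlations between the electrons of a metal \cite{Wigner}, and the
theory of the work function was begun by Wigner and Bardeen \cite{WB,Bardeen}.
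Lang and Kohn \cite{LK} computed work functions for the jellium surface with
density functional theory. Cole and Cohen \cite{CC} predicted that the image
force binds an electron even outside an insulator such as liquid helium. This is
the mechanism of Lemma \ref{le:image}. These works rely on approximations to the
many-body problem. We are not aware of an earlier proof, for the operator
\eqref{eq:H}, that the work function stays bounded or that it stays away from
zero as the body grows.

The rigorous theory of large quantum Coulomb systems has mostly been concerned
with energies. The thermodynamic limit is due to Lieb and Lebowitz \cite{LL} for
moving nuclei, to Lieb and Narnhofer \cite{LN} for the jellium, and to Fefferman
\cite{Fefferman} for crystals, see also \cite{HLS}. Lieb and Lebowitz also
derived the electrostatic energy of a net charge of the order of the surface
area. Uniform local estimates are available in Thomas--Fermi type models
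\cite{CLL}, where the maximum principle applies directly to the mean-field
potential. Lemma \ref{le:max} plays this role for the fluctuating potential of
the many-body state. In dimension one much more is known, and the quantum
jellium crystallizes at all densities \cite{JJ}.

The maximal number of electrons has been studied mainly for atoms and for
molecules with a fixed number of heavy nuclei, see for instance
\cite{Lieb,LSST,Nam}, and \cite{Solovej} for Hartree--Fock theory. The goal
there, known as the ionization conjecture, is to bound the excess charge by a
universal constant times the number of nuclei. Theorem \ref{th:bind} concerns
the complementary regime of many nuclei with bounded charges, where such a bound
is only of order $Z$. Our constants depend on the nuclear charges, so we make no
claim about heavy atoms.

The suppression of charge fluctuations at long wavelengths in the electron gas
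is a prediction of the theory of Bohm and Pines \cite{BP}. The area law was
derived for classical Coulomb systems by Martin and Yalcin \cite{MY} under
assumptions on the decay of correlations, and the review \cite{Martin} discusses
the related classical and quantum sum rules. Theorem \ref{th:macro} needs no
such assumption. For the classical planar jellium at the determinantal
temperature, the heavy-tailed edge of \cite{CGJ} was developed into a
description of the whole process of outliers in \cite{BG,BGNW}.

\end{document}
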